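\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\g{\mathfrak g}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\U{\mathcal U}
\newcommand\Walg{\mathcal W}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\Cat{\mathcal C}
\newcommand\F{\mathcal F}
\newcommand\Orb{\mathbb O}
\newcommand\Cov{\widetilde{\mathbb O}}
\newcommand\Ga{\mathsf G}
\newcommand\gr{\operatorname{gr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Tor{\operatorname{Tor}}
\newcommand\rk{\operatorname{rk}}
\newcommand\ch{\operatorname{ch}}
\newcommand\re{\operatorname{Re}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\numberwithin{equation}{section}
\title[Unipotent infinitesimal characters have minimal length]{Unipotent infinitesimal characters and a Bogomolov inequality for Dixmier algebras}
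\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
A cover of a nilpotent orbit in a complex semisimple Lie algebra has a canonical quantization, whose infinitesimal character is called unipotent. We prove that this character has the smallest length among the real parts of the infinitesimal characters of all Dixmier algebras lying over the cover. In particular, we get the sharp lower bound for the infinitesimal character of a primitive ideal with a given associated variety, and of a finite dimensional module over a finite W-algebra. Our second result expresses the bound through the character of the algebra of functions on the cover. The proofs are uniform in the Lie type and rest on the Bogomolov inequality for semistable sheaves.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Unipotent ideals and minimal length}
Let $G$ be a connected semisimple group over $\C$, with Lie algebra $\g$ and enveloping algebra $\U$. Let $\Orb\subset\g$ be a nilpotent orbit and $\Cov=G/H$ a finite cover of it. The algebra $\C[\Cov]$ has a canonical filtered quantization $\A(\Cov)$, see \cite{L2}, \cite{LMM}. Following Losev, Mason-Brown and Matvieievskyi, one calls the kernel of $\U\to\A(\Cov)$ a \emph{unipotent ideal}. We write $\lambda(\Cov)$ for its infinitesimal character.

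A much older principle says that unipotent representations should be those whose infinitesimal character is as short as the associated variety permits. Barbasch and Vogan \cite{BV} proved a statement of this kind for special unipotent representations, under an integrality condition. Minimal length also guides the lists of Barbasch \cite{Ba} and McGovern \cite{M2} for classical groups. The problem considered here is whether canonical quantizations obey this principle when no integrality condition is imposed.

The closest results known to us are of two kinds. First, one can compare a weight with its translates by the root or weight lattice. This leads to weak unipotence and its variants, see \cite{DM}. Second, Mason-Brown, Matvieievskyi and Yu \cite{MMY} obtain $\lambda(\Cov)$, for the covers in the image of their extended Sommers duality, as the shortest element of a set defined through the Langlands dual group. Their argument goes type by type.

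\subsection{Main results}
A \emph{Dixmier algebra} \cite{V} is an algebra $\B$ with a homomorphism $\U\to\B$ making it a Harish-Chandra bimodule of finite length. In Subsection \ref{SS_dagger} we use W-algebras to define when $\B$ \emph{lies over} $\Cov$. The algebra $\A(\Cov)$ lies over $\Cov$. Every primitive quotient of $\U$ with associated variety $\overline\Orb$ lies over $\Orb$.

\begin{Thm}\label{T_main}
The infinitesimal character $\lambda(\Cov)$ is real. If a Dixmier algebra with infinitesimal character $\mu$ lies over $\Cov$, then $|\re\mu|\geqslant|\lambda(\Cov)|$.
\end{Thm}

\begin{Cor}\label{C_main}
The minimum of $|\re\mu|$ over all primitive ideals of $\U$ with associated variety $\overline\Orb$ equals $|\lambda(\Orb)|$. Moreover, let $e\in\Orb$, let $N$ be a finite dimensional irreducible $U(\g,e)$-module with infinitesimal character $\mu$, and let $H\subset G_e$ be the preimage of its stabilizer in the component group of $G_e$. Then $|\re\mu|\geqslant|\lambda(G/H)|$.
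\end{Cor}

Thus the bound applies to every irreducible admissible representation of a real form of $G$, or of a covering of a real form, whose annihilator has associated variety $\overline\Orb$. We do not prove that the minimum is attained at a single real infinitesimal character.

The bound itself can be read off from commutative data. Let $T\subset G$ be a maximal torus, $r=\dim T$ and $b=(\dim H-r)/2$. Write $\C[\Cov]=\sum_\nu a_\nu\Ind_T^G\nu$ as a virtual $G$-module, the sum being finite, and set $m_k=\sum_\nu a_\nu|\nu|^{2k}$.

\begin{Thm}\label{T_formula}
We have $m_k=0$ for $k<b$, $m_b\neq0$, and
$$|\lambda(\Cov)|^2=\frac{m_{b+1}}{2(b+1)\,m_b}.$$
\end{Thm}

For an orbit with dominant neutral element $h$, McGovern's formula \cite{M1} gives $\sum a_\nu e^\nu=\prod(1-e^\alpha)$, the product being over the positive roots with $\alpha(h)\in\{0,1\}$. So $|\lambda(\Orb)|$ is determined explicitly by the weighted Dynkin diagram. For the minimal orbit of $\mathfrak{sp}_4$ we get $b=2$ and $m_k=10^k-8^k-2^k$ for $k>0$. The formula gives $480/192=5/2$, which agrees with the infinitesimal character $(3/2,1/2)$ of the Weil representation.

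\subsection{Content of this paper}
Section \ref{S_not} fixes notation, and Section \ref{S_prelim} recalls known facts. In Section \ref{S_char} we attach a power series to the $G$-character of a bimodule and prove a positivity property for it. In Section \ref{S_Bog} we bound the second nonzero order of this series by means of the Bogomolov inequality. In Section \ref{S_proofs} we compute that order for the canonical quantization and deduce the main results.

\section{Notation and conventions}\label{S_not}
{\bf Weights.} Let $\Lambda$ be the character lattice of $T$ and $W$ the Weyl group. We fix a $W$-invariant Euclidean norm on $\Lambda_\R$ whose square is rational on $\Lambda$. The space $\mathfrak t_\R=\Hom(\Lambda,\R)$ carries the dual norm. Infinitesimal characters are $W$-orbits in $\Lambda_\C$, the trivial module having character $\rho$. A module ``has infinitesimal character $\mu$'' if a power of the corresponding maximal ideal of the center annihilates it.

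{\bf Bimodules.} A Harish-Chandra bimodule is a finitely generated $\U$-bimodule whose adjoint $\g$-action integrates to $G$. Its associated variety lies in $\g^*\cong\g$. For a $G$-module $M$ and a finite dimensional $G$-module $V$ we put $[M:V]=\dim\Hom_G(V,M)$. The weight spaces of $V$ are denoted by $V_\nu$.

{\bf The cover.} We fix $e\in\Orb$ with $G_e^\circ\subset H\subset G_e$. Let $Q$ be the centralizer of an $\mathfrak{sl}_2$-triple containing $e$. We set $\Walg=U(\g,e)$ and $X=\operatorname{Spec}\C[\Cov]$.

\section{Dixmier algebras and projective functors}\label{S_prelim}
\subsection{Restriction to W-algebras}\label{SS_dagger}
Losev \cite{L1} constructed an exact tensor functor $M\mapsto M_\dagger$ from Harish-Chandra bimodules to $Q$-equivariant $\Walg$-bimodules. A good filtration on $M$ induces one on $M_\dagger$, and $\gr M_\dagger$ is the restriction of $\gr M$ to the Slodowy slice at $e$.

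\begin{defi}
A nonzero Dixmier algebra $\B$ \emph{lies over} $\Cov$ if all its nonzero sub-bimodules have associated variety $\overline\Orb$ and there is a $Q$-equivariant unital homomorphism from $\C[G_e/H]$ to the center of $\B_\dagger$.
\end{defi}

Let $J$ be a primitive ideal with associated variety $\overline\Orb$. By \cite{L1}, $(\U/J)_\dagger=\prod\End(N)$, where $N$ runs over one $Q$-orbit of finite dimensional irreducible $\Walg$-modules. These have the same infinitesimal character as $J$, and every orbit occurs. So $\U/J$ lies over $\Orb$, and also over the cover $G/H$ described in Corollary \ref{C_main}.

\subsection{Canonical quantizations}\label{SS_can}
We use the following facts from \cite{L2} and \cite{LMM}.
\begin{itemize}
\item[(C1)] $X$ has symplectic, hence Gorenstein canonical, singularities and a $G$-invariant volume form. The complement of $\Cov$ has codimension at least $2$.
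\item[(C2)] $\A(\Cov)$ is a Dixmier algebra with $\gr\A(\Cov)=\C[X]$ and $\A(\Cov)_\dagger\cong\C[G_e/H]$. In particular, it lies over $\Cov$.
\item[(C3)] $\Cov$ is birationally induced from a birationally rigid cover $\Cov_L$ for a Levi subgroup $L$. We have $\C[\Cov]\cong\Ind_L^G\C[\Cov_L]$ as $G$-modules, and $\lambda(\Cov)=\lambda(\Cov_L)$. The latter weight vanishes on the center of $\mathfrak l$.
\item[(C4)] If $\Cov$ is birationally rigid, then the singular locus of $X$ has codimension at least $4$, and $H$ has finitely many characters.
\end{itemize}

\subsection{Projective functors}\label{SS_proj}
Let $\B$ be a Dixmier algebra with an infinitesimal character, and let $\Cat$ be the category of finitely generated $G$-equivariant left $\B$-modules. Its Hom spaces are finite dimensional. On an object of $\Cat$, the differential of the $G$-action minus the action of $\g$ through $\B$ is a second $\g$-action, which commutes with $\B$. On $\B$ itself the two infinitesimal characters differ by a sign. Only lengths matter to us, so from now on $\mu$ denotes the character of the second action.

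Let $\theta_V$ be the functor of tensoring with a finite dimensional $G$-module $V$ and projecting to the character $\mu$. Direct summands of the $\theta_V$ are called projective functors. Through the second action they operate on the objects of $\Cat$ with character $\mu$.

Put $\mathcal X=W\mu\cap(\mu+\Lambda)$. Let $K$ be the real vector space with an orthonormal basis formed by the classes of the Verma modules with highest weights $x-\rho$, $x\in\mathcal X$. The inner product is the Euler form of category $\mathcal O$, and $\theta_V$ acts on $K$ by the matrix $(\dim V_{y-x})$.

By Bernstein and Gelfand \cite{BG}, there are finitely many indecomposable projective functors, and their operators on $K$ are linearly independent. So they form a basis of a subalgebra $\mathsf A\subset\End(K)$. The adjoint $\theta^*$ of a projective functor $\theta$ is projective and acts by the transposed matrix. Hence $\mathsf A$ is closed under transposition and is semisimple.

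\section{Asymptotics of characters}\label{S_char}
\subsection{The Gaussian series}
Let $M$ be a real linear combination of $G$-modules with finite multiplicities. A \emph{numerator} of $M$ is a finitely supported function $\nu\mapsto a_\nu$ on $\Lambda$ such that $[M:V]=\sum a_\nu\dim V_\nu$ for all $V$. It is unique up to averaging over $W$. A Harish-Chandra bimodule of finite length has a numerator, because its class is a combination of principal series. We put
$$\Ga_M(s)=\sum_\nu a_\nu e^{-s|\nu|^2},$$
and we let $n_M(x)$, $x\in\mathfrak t_\R$, be the average of $\sum a_\nu e^{i\nu(x)}$ under the group $\pm W$. Lowest order terms of such exponential sums are classical, see \cite{J}. We will need the next order.

Let $n_{M,j}$ be the Taylor term of $n_M$ of degree $j$. It vanishes for odd $j$. Since $\Ga_M(s)$ is the mean of $n_M$ for the Gaussian measure of covariance $2s$, we have
\begin{equation}\label{eq_gauss}
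\Ga_M(s)=\sum_{k\geqslant0}C_ks^k\int n_{M,2k}(y)e^{-|y|^2}dy,\qquad C_k>0.
\end{equation}

\subsection{Hilbert series}\label{SS_Hilb}
Fix a faithful self-dual $G$-module $V_0$ with a trivial summand, such that the sum of $\beta(y)^2$ over its weights $\beta$ is proportional to $|y|^2$. The last condition is achieved by taking a multiple and adding copies of simple ideals of $\g$.

A \emph{test module} is a module $E=V_0^{\oplus m}\oplus V\oplus V^*$ with $m\geqslant\dim V_0+\dim G+3$ and $V$ arbitrary. For a test module put
$$h_M(t)=\sum_k[M:S^kE]\,t^k,\qquad w_E(y)=\prod_\beta(1+\beta(y)^2)^{-1/2},$$
where $\beta$ runs over the weights of $E$ with multiplicities. Also put
$$d=\dim E-\dim H=\dim E-r-2b.$$
We abbreviate $h_{\C[X]}$ and $\Ga_{\C[X]}$ to $h_X$ and $\Ga_X$. All estimates in $t$ refer to $t\to1^-$.

\begin{Lem}\label{L_limit}
Suppose that $M$ has a numerator, that $n_{M,k}=0$ for $k<j$, and that $m>r+j$. Then
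$$\lim_{t\to1}(1-t)^{d+2b-j}h_M(t)=C\int n_{M,j}\,w_E\,dy,\qquad C>0.$$
\end{Lem}
\begin{proof}
Put $u=(1-t)/\sqrt t$. The graded character of the symmetric algebra of $E$ is $\prod_\beta|1-te^{i\beta(x)}|^{-1}$, since $E$ is self-dual. Therefore
$$(1-t)^{\dim E}h_M(t)=\int n_M(x)\prod_\beta\Bigl(1+\frac{4\sin^2(\beta(x)/2)}{u^2}\Bigr)^{-1/2}dx,$$
with the normalized Haar measure of the compact torus. We integrate over the Voronoi cell of $0$. As $V_0$ is faithful, the product there is at most $(1+c|x|^2/u^2)^{-m/2}$ for some $c>0$. Substitute $x=uy$ and use dominated convergence.
\end{proof}

\begin{Lem}\label{L_transfer}
Suppose that $M$ has a numerator and that, for every test module $E$,
$$h_M=\gamma_E(1-t)^{2-d}+O((1-t)^{3-d}).$$
Then $\Ga_M(s)=\gamma s^{b+1}+O(s^{b+2})$, where $\gamma$ is a limit of positive multiples of numbers $\gamma_E$.
\end{Lem}
\begin{proof}
Assume that the lowest nonzero term $n_{M,j}$ has degree $j<2b+2$. By Lemma \ref{L_limit}, it is orthogonal to all $w_E$. The functions $w_E$ are positive, vanish at infinity, and are closed under products.

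They also separate the orbits of $\pm W$. Indeed, suppose that they all agree at $y$ and $y'$. Sums over $W$-orbits in $\Lambda$ are virtual characters, so the polynomials $\prod_{w\in W}(1+\nu(wy)^2)$ and $\prod_{w\in W}(1+\nu(wy')^2)$ in $\nu$ coincide. Comparing linear factors gives $y'\in\pm Wy$.

Fix one test module $E_0$. By the Stone--Weierstrass theorem, the finite invariant measure $n_{M,j}w_{E_0}dy$ is zero, a contradiction.

So Lemma \ref{L_limit} applies with $j=2b+2$ and gives $\gamma_E=C\int n_{M,2b+2}w_E$. Take $E=V_0^{\oplus m}$, rescale $y$ by $\sqrt m$ and let $m\to\infty$. By dominated convergence and the choice of $V_0$, the numbers $m^{b+1+r/2}\gamma_E$ tend to a positive multiple of $\int n_{M,2b+2}e^{-|y|^2}$. Now use (\ref{eq_gauss}).
\end{proof}

\subsection{A positivity property}
The next proof applies the Perron--Frobenius theorem to a module with a positive basis, as in \cite{KM}.

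\begin{Prop}\label{P_pos}
Let $\B$ and $\mu$ be as in Subsection \ref{SS_proj}. There are nonzero projective objects $P_i\in\Cat$ and real numbers $p_i>0$ such that $M=\sum_{i,j}p_ip_j\Hom_\B(P_i,P_j)$ satisfies $n_M\geqslant0$ and
$$\Ga_M(s)=e^{-2s|\re\mu|^2}\sum_{k\geqslant 0}q_ks^k,\qquad q_k\geqslant0.$$
\end{Prop}
\begin{proof}
The objects $\theta\B$, with $\theta$ a projective functor, are projective and have finitely many indecomposable summands in total. Among these choose a minimal nonempty set $\{P_i\}$ whose additive hull is stable under projective functors. The space $\mathcal V=\bigoplus\R P_i$ is an $\mathsf A$-module. It carries the bilinear form $\langle P,P'\rangle=\dim\Hom_\Cat(P,P')$, which is invariant: $\langle\theta P,P'\rangle=\langle P,\theta^*P'\rangle$.

By minimality, the sum of all indecomposable projective functors acts on $\mathcal V$ by a matrix with positive entries. Let $p=\sum p_iP_i$ be its Perron--Frobenius vector. Any endomorphism of $\mathsf Ap$ preserves the eigenline $\R p$ and so is a scalar. Since $\mathsf A$ is semisimple, $\mathsf Ap$ is absolutely irreducible.

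Thus $\mathsf Ap$ embeds into the faithful module $K$, and an invariant bilinear form on it is unique up to a scalar. As $\langle p,p\rangle>0$, we can rescale the embedding so that it preserves the forms. Let $v=(v_x)$ be the image of $p$. Then
$$[M:V]=\langle\theta_Vp,p\rangle=\sum_{x,y\in\mathcal X}v_xv_y\dim V_{y-x}.$$

All elements of $\mathcal X$ have the same imaginary part, and their real parts have length $|\re\mu|$. So $n_M$ is the average of $|\sum_x v_xe^{i\re x}|^2$, and
$$\Ga_M(s)=\sum_{x,y}v_xv_ye^{-s|x-y|^2}=e^{-2s|\re\mu|^2}\sum_k\frac{(2s)^k}{k!}\Bigl|\sum_xv_x(\re x)^{\otimes k}\Bigr|^2.$$
This proves both claims.
\end{proof}

\section{The Bogomolov inequality}\label{S_Bog}
\subsection{Equivariant sheaves}
Fix a test module $E$. Let $F$ be an equivariant coherent sheaf on $X$, or on $\g$ with nilpotent support. We identify $F$ with its module of sections. Then $h_F$ is the Hilbert series of $(\C[E]\otimes F)^G$, graded by the degree in $E$. General $G$-orbits in $E$ are free, so
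\begin{equation}\label{eq_pole}
h_F\text{ has a pole of order at most }d-\dim\Orb+\dim\operatorname{Supp}F\text{ at }t=1.
\end{equation}

\begin{Prop}\label{P_Bog}
For every $G$-equivariant coherent sheaf $F$ on $X$ there is a number $\gamma(F)$ with
$$h_F-(\rk F)\,h_X=\gamma(F)(1-t)^{2-d}+O((1-t)^{3-d}).$$
\begin{enumerate}
\item If $F$ is reflexive, then $\gamma(F)\leqslant0$.
\item If $\Cov$ is birationally rigid, then $\gamma$ is an additive function on the ring $K^G(X^{reg})$, and $\gamma(FF')=\rk(F')\gamma(F)+\rk(F)\gamma(F')$.
\end{enumerate}
\end{Prop}
\begin{proof}
In Steps 1--3 we turn $F$ into a semistable sheaf of degree zero on a projective variety. In Steps 4 and 5 we restrict it to a surface.

{\it Step 1.} The graded algebra $R=\C[E\times X]^G$ is normal of dimension $d$, with $R_0=\C$. Put $Y=\operatorname{Proj}R$.

Let $E^\circ\subset E$ be the open set where the $m$ components in $V_0$ span $V_0$. It is the locus where some maximal minor is nonzero, and these minors are $G$-invariant. The group $G\times\C^\times$ is a closed subgroup of $\operatorname{GL}(V_0)$. Hence $E^\circ\times X$ is a principal $G\times\C^\times$-bundle over an open subset $Y^\circ\subset Y$. The complement of $E^\circ$ has codimension $m-\dim V_0+1$, so the complement of $Y^\circ$ has codimension at least $3$.

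By (C1), $Y^\circ$ has Gorenstein canonical singularities. The sheaf $\mathcal O(1)$ is invertible on $Y^\circ$, and the canonical sheaf there is $\mathcal O(-\dim E)$. Let $\F$ be the sheaf on $Y$ given by $(\C[E]\otimes F)^G$. On $Y^\circ$ it is the descent of $\mathcal O\boxtimes F$.

The smooth open subset $E^\circ/(H\times\C^\times)$ of $Y$ has complement of codimension at least $2$. On it $\F$ is the bundle attached to the fiber of $F$, an $H$-module $\tau$. Every line bundle on this subset has the form $\mathcal L_\chi(k)$, where $\mathcal L_\chi$ is attached to a character $\chi$ of $H$.

{\it Step 2.} We claim that $\deg\mathcal L_\chi=0$, the degree being taken with respect to $\mathcal O(1)$. Passing to a finite cover of $Y$, we may assume that $H=G_e^\circ$.

Let $T_e$ be a maximal torus of $H$ and $L_e$ its centralizer in $G$. We may assume that $T\supset T_e$ and that $\operatorname{Lie}T$ contains a neutral element $h$ for $e$ in $\mathfrak l_e$. A Chevalley involution inverting $T$ preserves $L_e$ and sends $h$ to $-h$, which is $L_e$-conjugate to $h$. So it preserves the orbit $L_ee$. Composing it with an inner automorphism from $L_e$, we get an automorphism $\sigma$ of $G$ that fixes $e$ and inverts $T_e$.

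Since $E$ is self-dual, its twist by $\sigma$ is isomorphic to $E$. So $\sigma$ induces an automorphism of $Y$ that preserves $\mathcal O(1)$ and takes $\mathcal L_\chi$ to its inverse. The claim follows.

{\it Step 3.} Let $F$ be reflexive. By Step 2, $\deg\F=0$. If a subsheaf of rank $j$ has determinant $\mathcal L_\chi(-k)$, then there is a nonzero homogeneous polynomial map $E\to\bigwedge^j\tau$ of degree $k$. Hence $k\geqslant0$, and the subsheaf has nonpositive degree. So $\F$ is slope semistable.

{\it Step 4.} Take a large divisible $N$ and $d-3$ general elements of $R_N$. They cut out a projective surface $\Sigma\subset Y^\circ$ with Du Val singularities, whose canonical sheaf is a power of $\mathcal O(1)$. For any given coherent $F$, the series
\begin{equation}\label{eq_surface}
(1-t^N)^{d-3}h_F(t)\quad\text{and}\quad\sum_{k\geqslant0}\chi(\Sigma,\F|_\Sigma(k))t^k
\end{equation}
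differ by a polynomial.

Let $F$ be reflexive of rank $\ell>0$. Then $\F|_\Sigma$ is reflexive, and it is semistable by Flenner's restriction theorem \cite{F}. Let $\pi:\Sigma'\to\Sigma$ be the minimal resolution, and let $\F'$ be $\pi^*(\F|_\Sigma)$ modulo torsion. Since the singularities are rational, $R\pi_*\F'=\F|_\Sigma$. The class $c_1=c_1(\F')$ is orthogonal to $\pi^*\mathcal O(1)$, hence also to $K_{\Sigma'}$. So the Riemann--Roch theorem gives
\begin{equation}\label{eq_RR}
\chi(\F|_\Sigma(k))-\ell\,\chi(\mathcal O_\Sigma(k))=\ch_2(\F')=\frac{c_1^2-\Delta}{2\ell},
\end{equation}
where $\Delta=2\ell c_2-(\ell-1)c_1^2$.

By the Hodge index theorem, $c_1^2\leqslant0$. Bogomolov's theorem says that $\Delta\geqslant0$ for a torsion free sheaf on a smooth projective surface that is semistable with respect to a nef and big class, see \cite[Theorem 7.3.3]{HL}. Now (\ref{eq_surface}) and (\ref{eq_RR}) give the expansion for reflexive $F$, with $\gamma(F)=N^{3-d}\ch_2(\F')\leqslant0$. An arbitrary $F$ agrees with its reflexive hull on $\Cov$, so its expansion follows from (\ref{eq_pole}).

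{\it Step 5.} Let $\Cov$ be birationally rigid. By (C4), $\Sigma$ is smooth and lies in the smooth part of $Y^\circ$, and $c_1(\F|_\Sigma)$ is torsion for every $F$. As in Step 4, we get $\gamma(F)=N^{3-d}\ch_2(\F|_\Sigma)$. Descent followed by restriction is a ring homomorphism $K^G(X^{reg})\to K(\Sigma)$, and (2) follows from the multiplicativity of the Chern character.
\end{proof}

\subsection{Harish-Chandra bimodules}
\begin{Prop}\label{P_bimod}
Let $\B$ lie over $\Cov$, let $P,P'\in\Cat$ be projective, and put $M=\Hom_\B(P,P')$. There is an integer $\rk M$, positive if $M\neq0$, such that for every test module
$$h_M-(\rk M)h_X=\gamma_E(1-t)^{2-d}+O((1-t)^{3-d}),\qquad\gamma_E\leqslant0.$$
\end{Prop}
\begin{proof}
We first find a $G$-stable good filtration of the $\U$-module $\B$ such that $\gr\B$ is pure, that is, has no nonzero submodule supported on $\partial\Orb$.

The largest left $\U$-submodule of $\B$ of smaller dimension is $G$-stable, hence a sub-bimodule, hence zero. So the Rees module $\B_\hbar$ of any $G$-stable good filtration is pure of dimension $\dim\Orb+1$. By Gabber's maximality principle \cite{Bj}, there is a largest finitely generated submodule $\B'\subset\B[\hbar^{\pm1}]$ containing $\B_\hbar$ with $\dim\B'/\B_\hbar\leqslant\dim\Orb-1$. It is graded and $G$-stable. By maximality $\B'/\hbar\B'$ is pure, so $\B'$ defines the required filtration.

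The bimodule $M$ is a summand of some $V^*\otimes\B\otimes V'$, so $\gr M$ is pure for the induced filtration. Filter $\gr M$ by the annihilators of the powers of the ideal of $\overline\Orb$, and refine this filtration by saturated submodules. We obtain torsion free equivariant $\C[\overline\Orb]$-modules $F_i$ whose fibers $\tau_i$ at $e$ are irreducible $G_e$-modules. The Slodowy slice is transversal to the orbits, so $\bigoplus\tau_i\cong M_\dagger$ as $Q$-modules.

Write $M=P^\vee\otimes_\B P'$ with $P^\vee=\Hom_\B(P,\B)$. Then $M_\dagger=P^\vee_\dagger\otimes_{\B_\dagger}P'_\dagger$ is an equivariant module over the center of $\B_\dagger$, and therefore over $\C[G_e/H]$. So $\bigoplus\tau_i$ is induced from an $H$-module $\tau$. It follows that $\bigoplus\Gamma(\Orb,F_i)$ is $G$-isomorphic to a reflexive sheaf $F$ on $X$ of rank $\dim\tau$. Put $\rk M=\dim\tau$.

The difference $h_F-h_M$ is the series of $\bigoplus\Gamma(\Orb,F_i)/F_i$. This module is finitely generated and supported on $\partial\Orb$. So the difference has nonnegative coefficients and, by (\ref{eq_pole}), a pole of order at most $d-2$. It remains to apply Proposition \ref{P_Bog}(1).
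\end{proof}

\begin{Cor}\label{C_ineq}
We have $\Ga_X(s)=cs^b(1-\Phi s+O(s^2))$ with $c>0$ and $\Phi\in\R$. Every Dixmier algebra with infinitesimal character $\mu$ lying over $\Cov$ satisfies $2|\re\mu|^2\geqslant\Phi$.
\end{Cor}
\begin{proof}
Let $\B$ be such an algebra. At least one exists by (C2), which also shows that $\C[X]$ has a numerator. Take $M$ from Proposition \ref{P_pos} and extend $\rk$ linearly, so that $\rk M>0$. Proposition \ref{P_bimod} and Lemma \ref{L_transfer} give
\begin{equation}\label{eq_compare}
\Ga_M=(\rk M)\Ga_X+\gamma s^{b+1}+O(s^{b+2}),\qquad\gamma\leqslant0.
\end{equation}

The series $h_M$ has a pole of order exactly $d$. The lowest Taylor term of $n_M$ is nonnegative, so by Lemma \ref{L_limit} its degree is $2b$. By (\ref{eq_gauss}), $q_k=0$ for $k<b$ and $q_b>0$. Together with (\ref{eq_compare}) this proves the first claim, with $q_b=c\rk M$. Comparing the coefficients of $s^{b+1}$, we get
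$$q_b\,(2|\re\mu|^2-\Phi)=q_{b+1}-\gamma\geqslant0,$$
which is the second claim.
\end{proof}

\section{The length of the unipotent character}\label{S_proofs}
\subsection{Computation of $\Phi$}
\begin{Prop}\label{P_Phi}
The character $\lambda(\Cov)$ is real, and $\Phi=2|\lambda(\Cov)|^2$.
\end{Prop}
\begin{proof}
{\it Step 1.} In the notation of (C3), a numerator of $\C[\Cov_L]$ for the semisimple group $L/Z(L)^\circ$ is also a numerator of $\C[\Cov]$. So we may assume that $\Cov$ is birationally rigid. Put $\B=\A(\Cov)$. Choose $\mu$ in its $W$-orbit to be dominant for the positive integral roots.

Let $\mathfrak a\subset\Lambda_\R$ be the fixed space of the stabilizer of $\mu$ in $W$. Let $S$ be the set of weights $\mu+\nu$, where $\nu\in\Lambda\cap\mathfrak a$ is dominant for the same roots. These weights have the same stabilizer as $\mu$, and $\re S$ is Zariski dense in $\mathfrak a$. For $x=w\mu\in\mathcal X$ and $\lambda\in\mathfrak a_\C$ put $x(\lambda)=w\lambda$.

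For $\lambda\in S$ the translation functor $T_\lambda$ from $\mu$ to $\lambda$ is an equivalence. It takes the class of the Verma module with parameter $x$ to the one with parameter $x(\lambda)$, see \cite{BG}. Put $M_{\lambda,\lambda'}=\Hom_\B(T_\lambda\B,T_{\lambda'}\B)$.

Extend the functional $\theta\mapsto\dim\Hom_\Cat(\theta\B,\B)$ from $\mathsf A$ to $\End(K)$, and apply it to $T_{\lambda'}^{-1}\circ(\,\cdot\otimes V)\circ T_\lambda$. We find real numbers $D_{xy}$, independent of $\lambda,\lambda'$, with $[M_{\lambda,\lambda'}:V]=\sum D_{xy}\dim V_{y(\lambda')-x(\lambda)}$. Hence the Gaussian series of $M_{\lambda,\lambda'}$ is the value at $(\xi,\eta)=(\re\lambda,\re\lambda')$ of
\begin{equation}\label{eq_family}
\sum_{x,y}D_{xy}e^{-s|x(\xi)-y(\eta)|^2}=e^{-s(|\xi|^2+|\eta|^2)}\sum_kf_k(\xi,\eta)s^k.
\end{equation}
Here $f_k$ is a polynomial on $\mathfrak a\times\mathfrak a$ of bidegree $(k,k)$.

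{\it Step 2.} Put $N=M_{\lambda,\mu}$ and $N'=M_{\mu,\lambda'}$. These are nonzero projective right and left $\B$-modules, and $M_{\lambda,\lambda'}=N\otimes_\B N'$. Choose $G$-stable good $\B$-module filtrations. Let $\ell,\ell'>0$ be the ranks of $\gr N,\gr N'$ on $X$. We claim that, for $j>\dim X$, the $G$-characters of
$$N\otimes_\B N'\quad\text{and}\quad\sum_{i\leqslant j}(-1)^i\Tor_i^{\C[X]}(\gr N,\gr N')$$
differ, up to sign, by the character of a $G$-submodule of $\Tor_j$.

Let $\mathcal T_i$ be the Tor groups of the Rees modules over the Rees algebra of $\B$. They are finitely generated over the Rees algebra of $\U$, which acts on $N$ from the left. For $i>0$ they are killed by a power of $\hbar$. There are exact sequences
$$0\to\mathcal T_i/\hbar\mathcal T_i\to\Tor_i^{\C[X]}(\gr N,\gr N')\to\ker(\hbar|_{\mathcal T_{i-1}})\to0.$$
The characters of the cokernel and the kernel of $\hbar$ on $\mathcal T_i$ agree for $i>0$, and for $i=0$ they differ by the character of $N\otimes_\B N'$. Taking the alternating sum proves the claim.

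The sheaf $\Tor_j$ is supported on the singular locus of $X$, so its series is $O((1-t)^{4-d})$ by (C4) and (\ref{eq_pole}). Now Proposition \ref{P_Bog}(2) and Lemma \ref{L_transfer} give
\begin{equation}\label{eq_add}
\begin{gathered}
\Ga_N-\ell\,\Ga_X=O(s^{b+1}),\qquad\Ga_{N'}-\ell'\Ga_X=O(s^{b+1}),\\
\Ga_{N\otimes_\B N'}-\ell'\Ga_N-\ell\,\Ga_{N'}+\ell\ell'\Ga_X=O(s^{b+2}).
\end{gathered}
\end{equation}

{\it Step 3.} By (\ref{eq_add}) and Corollary \ref{C_ineq}, on $\re S\times\re S$ we have $f_k=0$ for $k<b$ and $f_b=c\ell\ell'\neq0$. Put $g=f_{b+1}/f_b$ and $\mu_0=\re\mu$. The coefficient of $s^{b+1}$ in the last relation of (\ref{eq_add}) yields
$$g(\xi,\eta)-g(\xi,\mu_0)-g(\mu_0,\eta)+g(\mu_0,\mu_0)=0.$$
By density this is an identity of rational functions. Its four terms are homogeneous of the distinct bidegrees $(1,1)$, $(1,0)$, $(0,1)$ and $(0,0)$, so each of them vanishes. Thus $f_{b+1}=0$, and (\ref{eq_family}) equals
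\begin{equation}\label{eq_final}
f_b(\xi,\eta)\,s^b\bigl(1-(|\xi|^2+|\eta|^2)s\bigr)+O(s^{b+2}).
\end{equation}
Taking $\xi=\eta=\mu_0$ gives $\Phi=2|\mu_0|^2$.

Finally, $z=\operatorname{Im}\mu$ lies in $\mathfrak a$ and satisfies $x(z)=z$ for all $x\in\mathcal X$. So the left side of (\ref{eq_family}) at $\xi=\eta=\mu_0+uz$ does not depend on $u\in\R$. By (\ref{eq_final}), neither does $|\mu_0+uz|$. Hence $z=0$.
\end{proof}

\subsection{Proofs of the main results}
Theorem \ref{T_main} is the combination of Corollary \ref{C_ineq} and Proposition \ref{P_Phi}. The same two statements give Theorem \ref{T_formula}, because $\Ga_X(s)=\sum_k(-s)^km_k/k!$.

The lower bounds in Corollary \ref{C_main} follow from Theorem \ref{T_main} applied to $\U/J$, see Subsection \ref{SS_dagger}. The kernel of $\U\to\A(\Orb)$ is completely prime and has an infinitesimal character, so it is primitive. Its associated variety is $\overline\Orb$, and it attains the minimum. \qed

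\end{document}
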